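\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\CB}{\operatorname{CB}}
\newcommand{\FF}{\operatorname{FF}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
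\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Partial decompositions of free products and the boundary of Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Free groups; Common basis complex; Outer space; Cohen--Macaulay posets}
\subjclass[2020]{20F65, 20E05, 20E06, 05E45}

\begin{document}

\begin{abstract}
We prove that the poset of partial decompositions of the free group $F_n$ and the poset of its free factor systems are both Cohen--Macaulay of dimension $2n-3$. The first statement strengthens the theorem of Br\"uck--Miller--Piterman that the common basis complex of $F_n$ is spherical. The second implies that the simplicial boundary of Outer space is a wedge of $(2n-3)$-spheres, which is the $\Out(F_n)$-analogue of Rognes' connectivity conjecture. Both statements extend to all finitely generated free products. We also compute the homology of the common basis complex as an $\Aut(F_n)$-module.
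\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two analogues of Rognes' conjecture and the main theorem}

Rognes \cite{Rog92} conjectured that the common basis complex of $R^n$ is a wedge of $(2n-3)$-spheres whenever the ring $R$ is Euclidean or local. This is true for fields \cite{MPW}, false for some Euclidean number rings \cite{BMP26}, and open for $\Z$. Br\"uck--Miller--Piterman \cite[Theorem 1.1]{BMP25} proved the corresponding statement for the free group $F_n$:
\[ \CB(F_n)\simeq \bigvee S^{2n-3}. \]
Here the simplices of $\CB(F_n)$ are the sets of non-trivial proper free factors that are generated by subsets of a single basis. By \cite[Theorem 2.9]{BPW}, this complex is related by an $\Aut(F_n)$-equivariant homotopy equivalence to the poset $\PD(F_n)$ of partial decompositions. Their theorem leaves two questions open.

The first is whether all links in $\PD(F_n)$ are spherical too, that is, whether $\PD(F_n)$ is Cohen--Macaulay. This was asked by Piterman--Welker \cite[Question 6.6]{PiW}.

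The second concerns $\Out(F_n)$. Replacing free factors by their conjugacy classes turns $\PD(F_n)$ into the poset $\FF(F_n)$ of free factor systems of Handel--Mosher \cite{HM}, denoted $\PD^{conj}(F_n)$ in \cite{BMP25}. Br\"uck--Gupta \cite[Theorem B]{BG} showed that $\FF(F_n)$ is homotopy equivalent to the simplicial boundary of Outer space and is $(n-2)$-connected, and they asked for its homotopy type \cite[Question 1.1]{BG}. The expectation formulated in \cite[Section 1.5.4]{BMP25} is that it is $(2n-4)$-connected. Petersen--Wade \cite{PeW} proved an analogue for handlebody groups. More recently, Br\"uck \cite{Bru26} proved that adding all graphs that are not $3$-edge connected, together with their faces, does not change the homotopy groups of the boundary below degree $2n-3$. To our knowledge, $n-2$ has remained the best general bound for its connectivity.

We answer both questions. Throughout, ``Cohen--Macaulay'' is meant in the homotopical sense of Quillen \cite{Qui78}.

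\begin{theorem}\label{thm:main}
For $n\geq 2$, the posets $\PD(F_n)$ and $\FF(F_n)$ are Cohen--Macaulay of dimension $2n-3$. Each of them is homotopy equivalent to a wedge of infinitely many $(2n-3)$-spheres, and hence so are $\CB(F_n)$ and the simplicial boundary of Outer space.
\end{theorem}

\subsection{Free products and the top homology}

Let $G$ be a finitely generated group. A \emph{partial decomposition} of $G$ is a set $a=\{A_1,\dots,A_k\}$ of $k\geq0$ non-trivial subgroups such that
\[ G=A_1*\dots*A_k*F_m \]
for some free subgroup $F_m$ of rank $m\geq 0$. The set $\cA=\{[A_1],\dots,[A_k]\}$ of conjugacy classes is called a \emph{free factor system}. We write $a\leq b$ if each member of $a$ is contained in a member of $b$, and we order free factor systems in the same way up to conjugacy. Let $\PD(G,a)$ be the poset of partial decompositions strictly between $a$ and $\{G\}$, and let $\FF(G,\cA)$ be the poset of free factor systems strictly between $\cA$ and $\{[G]\}$. For $k=0$ these are $\PD(F_m)$ and $\FF(F_m)$.

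\begin{theorem}\label{thm:products}
If $G\neq1$ and $a\neq\{G\}$, then $\PD(G,a)$ and $\FF(G,\cA)$ are Cohen--Macaulay of dimension $2m+k-3$, and neither is contractible.
\end{theorem}

Earlier connectivity bounds for $\FF(G,\cA)$ are due to Br\"uck--Piterman \cite{BP}. Our proof does not use the theorem of \cite{BMP25}, and it sharpens that theorem in one more way. Let $\cT_{n+1}$ be the complex of trees with $n+1$ labelled leaves and no bivalent vertices, and put
\[ W_{n+1}=\mathrm{sgn}\otimes\widetilde H_{n-3}(\cT_{n+1};\Z). \]
This is the Whitehouse module of the symmetric group $\Sym_{n+1}$. It has rank $(n-1)!$, and its restriction to $\Sym_n$ is the Lie representation \cite{RW}. We embed $\Sym_{n+1}$ in $\Aut(F_n)$ by permuting the edges of the \emph{theta graph}, which has two vertices joined by $n+1$ edges.

\begin{theorem}\label{thm:homology}
For $n\geq2$, there is an isomorphism of $\Aut(F_n)$-modules
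\[ \widetilde H_{2n-3}(\CB(F_n);\Z)\cong \Ind_{\Sym_{n+1}}^{\Aut(F_n)}W_{n+1}, \]
and $\widetilde H_{2n-3}(\FF(F_n);\Z)$ is a quotient of this module.
\end{theorem}

\subsection{Geometric models and the strategy of proof}

We work with complexes of graphs of groups with a base vertex. Call the closures of the components of the complement of the base vertex \emph{lobes}. For $\FF(F_n)$, we pass from the boundary of Auter space to its contractible simplicial closure in two stages. We first add the graphs with several lobes, which does not change the homotopy type. We then add those with one lobe, in order of decreasing valence $h$ of the base vertex. Deleting the base vertex from such a graph leaves a graph of rank $n-h+1$ with $h$ legs. Since $h\geq2$, the rank has dropped, and induction applies. The loss of $2(h-1)$ degrees of connectivity is made up by the legs. For free products, the induction is short by one degree at the theta graphs, and we recover that degree by comparison with the free case.

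Several ingredients have precedents. Filtering by the base vertex is the idea behind the degree theorems of Hatcher--Vogtmann \cite{HV} and Aygun--Miller \cite{AM}, and our \emph{stems} are a variant of the pillars used in \cite{AM,BMP25}. That cut vertices can be discarded was shown in unbased settings by Conant--Gerlits--Vogtmann \cite{CGV} and Br\"uck \cite{Bru26}; the latter also found that theta graphs contribute $(n-1)!$ spheres each. Graphs with one lobe, and the use of a univalent base vertex as a cone point, are familiar from the graph models of the little discs operad \cite{LV,SW}. Section~\ref{sec:legs} adapts Harer's treatment of punctures in curve complexes \cite{Har}. The comparison of partial decompositions with splittings in Section~\ref{sec:PD} is a relative version of the one in \cite{BMP25}.

\subsection{Consequences and questions}

\subsubsection{Graph homology}
Let $\mathrm{GC}^{(n)}$ be Kontsevich's commutative graph complex over $\Q$ in rank $n$, with graphs oriented by an ordering of their edges and graded by the number of edges. As anticipated in \cite[Section 1.5.4]{BMP25}, sphericity expresses its homology as group homology.

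\begin{corollary}\label{cor:graph}
Let $n\geq2$ and $M_n=\widetilde H_{2n-3}(\FF(F_n);\Q)$. Then $H_j(\Out(F_n);M_n)\cong H_{2n-1+j}(\mathrm{GC}^{(n)})$ for all $j\in\Z$. This group vanishes for $j\leq0$. For $j=1$, it is dual to the weight $n$ part of the Grothendieck--Teichm\"uller Lie algebra $\mathfrak{grt}_1$.
\end{corollary}

The vanishing statement is a theorem of Willwacher \cite{Wil}, of which we obtain a new proof. The last statement uses his identification of $\mathfrak{grt}_1$.

\subsubsection{What remains open}
Our results say nothing about $\CB(\Z^n)$. They also concern unreduced Outer space. The boundary of reduced Outer space, studied by Vogtmann \cite{Vog}, has a different homotopy type already for $n=2$, and we do not determine it.

\subsection{Outline}
Section~\ref{sec:setup} fixes notation and recalls standard facts. Section~\ref{sec:legs} treats splittings with legs, and Section~\ref{sec:based} treats splittings with a base vertex. We prove the connectivity bounds for $\FF$ in Section~\ref{sec:FF} and for $\PD$ in Section~\ref{sec:PD}. In Section~\ref{sec:end}, we construct non-zero cycles and deduce the results above.

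\section{Setup, preliminaries}\label{sec:setup}

\subsection{Connectivity and poset terminology}

We identify posets with their order complexes and simplicial complexes with their posets of non-empty simplices. Comparable poset maps are homotopic. We use Quillen's fiber theorem \cite{Qui78}: a poset map $f\colon P\to Q$ is a homotopy equivalence if $f^{-1}(Q_{\geq q})$ is contractible for all $q\in Q$.

For a complex $Z$, let $\kappa(Z)\in\{0,1,\dots,\infty\}$ be the largest $c$ such that $Z$ is $(c-2)$-connected. Thus $\kappa(S^d)=d+1$, including for $S^{-1}=\emptyset$, and
\[ \kappa(Z*Z')\geq\kappa(Z)+\kappa(Z'). \]

Let $Z'\subseteq Z$ be a subcomplex. We say that $Z$ is obtained from $Z'$ by \emph{attaching} a family of pairs $(K,K')$ if each $K$ is a contractible subcomplex of $Z$, we have $K'=K\cap Z'$, and every simplex outside $Z'$ lies in exactly one $K$.

\begin{lemma}\label{lem:attach}
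In this situation, $H_j(Z,Z')\cong\bigoplus\widetilde H_{j-1}(K')$, and the following hold.
\begin{enumerate}
\item If every $K'$ is contractible, then $Z'\hookrightarrow Z$ is a homotopy equivalence.
\item If $\kappa(Z)\geq c$ and $\kappa(K')\geq c$ for every $K'$, then $\kappa(Z')\geq c$.
\item If every $K'$ lies in a contractible subcomplex of $Z'$, then $\kappa(Z')\geq\kappa(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to homotopy, $Z$ is obtained from $Z'$ by attaching a cone to each $K'$. This gives the homology statement and (1). In (2), the pair $(Z,Z')$ is $(c-1)$-connected. In (3), each inclusion $K'\to Z'$ extends over $K$, so $Z'$ is a retract of $Z$.
\end{proof}

\begin{lemma}\label{lem:join}
Let $K_1,\dots,K_p$ be contractible complexes with subcomplexes $K_j'\subseteq K_j$. Then
\[ \bigcup_{j=1}^p K_1*\dots*K_j'*\dots*K_p\simeq S^{p-2}*K_1'*\dots*K_p'. \]
\end{lemma}

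\begin{proof}
For $p=2$, the left side is a union of two contractible complexes that intersect in $K_1'*K_2'$. The general case follows by induction.
\end{proof}

Similarly, if $P_1,\dots,P_p$ are the proper parts of bounded posets with at least two elements, then the proper part of the product of these posets is homotopy equivalent to
\begin{equation}\label{eq:product}
S^{p-2}*P_1*\dots*P_p;
\end{equation}
see \cite[Theorem 5.1]{Wal}.

\subsection{Algebraic complexes}

Let $a$ be a partial decomposition of $G$ and $\cA$ its free factor system, with $k$ and $m$ as in the introduction. We call $m$ the \emph{corank} and
\[ \ell(a)=\ell(\cA)=2m+k-1 \]
the \emph{length}. We call $a$ \emph{full} if $m=0$. We call $a$ and $\cA$ \emph{proper} if $\ell\geq1$, which means that $G\neq1$ and $a\neq\{G\}$. For a free factor $N$, let $a|_N$ be the set of members of $a$ contained in $N$. Let $\cA|_N$ be the set of $N$-conjugacy classes of those subgroups of $N$ whose $G$-conjugacy class lies in $\cA$.

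\begin{lemma}\label{lem:intervals}
If $y\leq z$ are partial decompositions, then $y|_N$ is a partial decomposition of $N$ for each $N\in z$, and
\[ [y,z]\cong\prod_{N\in z}\big[y|_N,\{N\}\big],\qquad \ell(y)-\ell(z)=\sum_{N\in z}\ell(y|_N). \]
The same holds for free factor systems. In particular, $\ell$ is strictly decreasing on both posets.
\end{lemma}

\begin{proof}
By the Kurosh subgroup theorem, $N$ is the free product of a free group and one conjugate of each member of $y$ that is conjugate into $N$. This shows that free factor systems restrict. For partial decompositions, $\gen{y|_N}$ is a free factor of $G$ contained in $N$, hence a free factor of $N$. A complement is isomorphic to the quotient of $N$ by the normal closure of $y|_N$, which we have just seen to be free. Conversely, partial decompositions of the members of $z$ combine to one of $G$. The corank of $y$ is the sum of the coranks of $z$ and of the $y|_N$, which gives the formula for $\ell$.
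\end{proof}

\subsection{Geometric complexes}\label{sec:geometric}

A \emph{splitting} of $G$ is an action on a simplicial tree $T$ without inversions, with trivial edge stabilizers and with finite quotient graph $\Gamma(T)$. It is \emph{trivial} if $T$ is a point. The conjugacy classes of the non-trivial vertex stabilizers form a free factor system $\cF(T)$. We say that $T$ is \emph{relative to $\cA$} if $\cA\leq\cF(T)$, and that it is \emph{filling} if $\cA=\cF(T)$.

Let $L$ be a free $G$-set with $h<\infty$ orbits. An \emph{$L$-splitting} is a splitting with an equivariant map from $L$ to the vertices of $T$. We picture the elements of $L$ as half-open edges, called \emph{legs}, attached to $T$. An $L$-splitting is \emph{stable} if at each vertex with trivial stabilizer the number of edges and legs is at least three. We consider splittings up to equivariant isomorphism respecting the legs, and we write $T'\leq T$ if $T'$ is obtained from $T$ by collapsing orbits of edges. We always exclude two degenerate cases: $G=1$ with $h\leq2$, and $G\cong\Z$ with $\cA=\emptyset$ and $h=0$.

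The non-trivial stable $L$-splittings relative to $\cA$ are the simplices of a finite-dimensional simplicial complex $\cS(G,\cA,L)$. The vertices of the simplex $T$ correspond to the edges of $\Gamma(T)$, and the trivial splitting plays the role of the empty simplex. Collapse maps between stable splittings are unique. The link of $T$ is the join
\begin{equation}\label{eq:link}
\mathop{\text{\Large$*$}}_{v}\ \cS(G_v,\cA|_{G_v},L_v),
\end{equation}
where $v$ runs over representatives of the orbits of vertices, and $L_v$ is the set of edges and legs at $v$. A refinement of $T$ is filling exactly if the corresponding, possibly trivial, splittings of all $G_v$ are filling.

These facts are standard. For $G=F_n$ and $\cA=\emptyset$, we obtain Hatcher's complex of spheres in $\#_n(S^1\times S^2)$ with $h$ balls removed \cite{Hat}. For general $G$, see \cite{HM} and \cite[Appendix A]{GL17}. Legs can be eliminated by adding one free factor $\Z$ for each orbit of legs and passing to a link.

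Let $\cK(G,\cA,L)$ be the poset of filling stable $L$-splittings, including the trivial one if it is filling. If $\cA$ is proper, let $\partial\cS(G,\cA,L)$ be the subcomplex of splittings that are not filling. The simplicial boundary of Outer space is $\partial\cS(F_n,\emptyset,\emptyset)$. The poset $\cK(G,\cA,\emptyset)$ is the spine of relative Outer space, and our one deep input is its contractibility.

\begin{theorem}[{Guirardel--Levitt \cite[Theorem 6.1]{GL07}}]\label{thm:GL}
If $G$ is finitely generated and $\cA$ is proper, then $\cK(G,\cA,\emptyset)$ is contractible.
\end{theorem}

\section{Forgetting legs}\label{sec:legs}

In the next lemma, we omit $G$ and $\cA$ from the notation and regard $L$ as a discrete space.

\begin{lemma}\label{lem:forget}
Let $L'=L\sqcup Gu$ have one more orbit than $L$. Then $\cK(L')\simeq\cK(L)$ and $\cS(L')\simeq\cS(L)*L$. If $\cA$ is proper, then also $\partial\cS(L')\simeq\partial\cS(L)*L$.
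\end{lemma}

\begin{proof}
Given a stable $L'$-splitting, delete the legs in $Gu$. If the vertex that carried $u$ is now unstable, then it has either two edges, which we merge, or one edge and one leg, in which case we collapse the edge. Doing this equivariantly defines an order-preserving map $f$ to stable $L$-splittings, and $f$ preserves $\cF$.

A preimage of $T$ is obtained by attaching $u$ to a vertex of $T$, to the midpoint of an edge, or to the midpoint of a leg. So $f^{-1}(T)$ is the poset of vertices, edges and legs of the tree $T$, which is contractible. If $f(T')\geq T$, then $T'$ has a largest collapse that lies in $f^{-1}(T)$: collapse exactly the edges lying over edges of $f(T')$ that are collapsed in $T$. This gives a decreasing poset retraction of $\{T': f(T')\geq T\}$ onto $f^{-1}(T)$. By the fiber theorem, $\cK(L')\simeq\cK(L)$.

For $l\in L$, let $c_l$ be the vertex of $\cS(L')$ obtained from the trivial splitting by attaching $u$ to the leg $l$. A splitting has $c_l$ as a vertex exactly if $u$ is attached to $l$. Let $\cS^\circ$ be the subcomplex of simplices that contain no $c_l$. The preimage of $T$ in $\cS^\circ$ is the poset of vertices and edges of $T$. So the argument above shows that $f\colon\cS^\circ\to\cS(L)$ is a homotopy equivalence. The vertices $c_l$ are pairwise non-adjacent, and $f$ maps the link of each isomorphically onto $\cS(L)$. Hence $\cS(L')\simeq\cS(L)*L$. If $\cA$ is proper, then every $c_l$ lies in $\partial\cS(L')$, and the same argument applies to $\partial\cS$.
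\end{proof}

The case $G=F_n$, $L=\emptyset$ of the first part below is due to Hatcher \cite{Hat} and Br\"uck--Gupta \cite{BG}.

\begin{proposition}\label{prop:legs}
Suppose that $L$ has $h$ orbits.
\begin{enumerate}
\item If $\cA$ is proper, then $\cS(G,\cA,L)$ is contractible. For $h\leq1$, the map $T\mapsto\cF(T)$ is a homotopy equivalence $\partial\cS(G,\cA,L)\to\FF(G,\cA)$. For $h\geq1$, we have
\[ \kappa(\partial\cS(G,\cA,L))\geq\kappa(\FF(G,\cA))+h-1. \]
\item If $\cA=\{[G]\}$ and $h\geq1$, then $\kappa(\cS(G,\cA,L))\geq h-1$.
\item If $G=1$, then $\cS(G,\emptyset,L)=\cT_h$ is a wedge of $(h-2)!$ spheres of dimension $h-4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (2) and (3) follow from Lemma~\ref{lem:forget}, starting with the empty complex at $h=1$ and $h=3$, respectively. For $G\cong\Z$, $\cA=\emptyset$ and $h=1$, both $\cS$ and $\cK$ are a point, while $\partial\cS$ and $\FF$ are empty. We start our inductions on $h$ there for this group.

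Every $\cK(G,\cA,L)$ is contractible. If $\cA$ is proper, this follows from Theorem~\ref{thm:GL} and Lemma~\ref{lem:forget}; otherwise the trivial splitting is a minimum. Now let $\cA$ be proper. By \eqref{eq:link}, the filling splittings that refine a given $T$ form the contractible poset $\prod_v\cK(G_v,\cA|_{G_v},L_v)$. So the inclusion $\cK\to\cS$ is a homotopy equivalence and $\cS$ is contractible.

For $h=0$, the map $T\mapsto\cF(T)$ reverses the order. The preimage of $\FF(G,\cA)_{\geq\cB}$ is $\cS(G,\cB,\emptyset)$, which is contractible, so the map is a homotopy equivalence. The statements for $h\geq1$ follow from Lemma~\ref{lem:forget} and its proof.
\end{proof}

\section{Based splittings}\label{sec:based}

In this section, $A$ is a subgroup of $G\neq 1$ such that either $[A]\in\cA$, or $A=1$ and $\cA=\emptyset$.

\begin{definition}
A \emph{based splitting} is a splitting $T$ relative to $\cA$ with a vertex $x$ fixed by $A$, such that every vertex outside $Gx$ with trivial stabilizer has at least three edges. The non-trivial based splittings form a complex $X=X(G,\cA,A)$, and those that are not filling form a subcomplex $\partial X$. If $\cA$ is $\{[A]\}$ or $\emptyset$, we write $X(G,A)$.
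\end{definition}

If $A\neq1$, then $x$ is determined by $A$, so $X=\cS(G,\cA,\emptyset)$. If $A=1$, let $\cS_1=\cS(G,\emptyset,G)$ be the complex with one orbit of legs. Placing the base vertex at the leg $1\in G$ identifies $\cS_1$ with a subcomplex of $X$. The remaining based splittings have a base vertex with trivial stabilizer and a single edge. They arise from stable one-legged splittings, possibly trivial, by turning the leg into an edge. Hence, for a vertex $c$,
\begin{equation}\label{eq:cone}
X=c*\cS_1\quad\text{and}\quad\partial X=c*\partial\cS_1\qquad\text{if }A=1.
\end{equation}
In all cases, $X$ is contractible if $A\neq G$ and empty if $A=G$.

\subsection{Wedges and lobes}
A based splitting is the convex hull of $Gx$. Indeed, a component of the complement of the hull would be a finite tree with trivial stabilizers, and so would contain a forbidden leaf.

Suppose that $G$ is the amalgamated product of subgroups $G_1,\dots,G_p$ along a common subgroup $C$. Let $(T_j,x_j)$ be a possibly trivial based splitting of $G_j$ in which $C$ fixes $x_j$. The \emph{wedge} $T_1\vee\dots\vee T_p$ is obtained from $\bigsqcup_j G\times_{G_j}T_j$ by identifying $[g,x_1],\dots,[g,x_p]$ for each $g\in G$. It is the Bass--Serre tree of the graph of groups obtained by identifying the base vertices of the $\Gamma(T_j)$ and amalgamating their groups along $C$. It contains $T_j$ as the convex hull of $G_jx$, and so determines $T_j$. Since wedges commute with collapses, they embed the join of the complexes of based splittings of the $G_j$ in that of $G$.

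A \emph{lobe} of a based splitting $T$ is the closure of a component of the complement of the base vertex in $\Gamma(T)$. Suppose that $G_x=A$. For the $j$-th lobe, let $T_j$ be the component through $x$ of its preimage in $T$, and let $G_j$ be the stabilizer of $T_j$. We call the $G_j$ the \emph{lobe groups}. They strictly contain $A$, the group $G$ is their amalgamated product along $A$, and $T$ is the wedge of the $T_j$.

\subsection{Valence and stems}
The \emph{valence} of $T$ is the valence of the base vertex of $\Gamma(T)$. The \emph{stem} of $T$ is obtained by collapsing all edges of $\Gamma(T)$ that do not meet the base vertex. This changes neither $G_x$, nor the valence, nor the number of lobes. Each lobe of a stem $\tau$ is either a loop or has exactly one vertex other than the base vertex. Let $\Delta_\tau$ be the closed simplex $\tau$, and let $\mathcal L_\tau$ be the join \eqref{eq:link} taken over the vertices other than the base vertex. The splittings with stem $\tau$ are the simplices $\tau*\sigma$ with $\sigma\in\mathcal L_\tau$ possibly empty.

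\begin{lemma}\label{lem:valence}
Collapsing an edge of $\Gamma(T)$ at the base vertex either strictly enlarges $G_x$ or strictly increases the valence.
\end{lemma}

\begin{proof}
If $G_x$ is unchanged, then the edge is not a loop and its other endpoint has trivial group. That endpoint has valence at least three.
\end{proof}

Finally, let $\tau$ be a stem with $G_x=A$ whose vertices outside $Gx$ have trivial stabilizers. A \emph{label} of a lobe is a choice $\lambda$ of one edge of $\tau$ at $x$ over each half-edge of that lobe at the base vertex. Let $H_\lambda$ be generated by all $g\in G$ such that the segment from $x$ to $gx$ begins in $\lambda$, ends in $g\lambda$, and has no interior point in $Gx$. Choose labels $\lambda_1,\dots,\lambda_p$ for all lobes. The usual presentation of the fundamental group of a graph of groups gives
\begin{equation}\label{eq:labels}
G=A*H_{\lambda_1}*\dots*H_{\lambda_p},
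\end{equation}
and $\tau$ is the wedge of the trivial splitting of $A$ and of free actions of the $H_{\lambda_j}$. The tree for $H_{\lambda_j}$ has the $j$-th lobe as its quotient and $\lambda_j$ as its set of edges at $x$.

\section{Connectivity of \texorpdfstring{$\FF$}{FF}}\label{sec:FF}

This section proves the following bound.

\begin{theorem}\label{thm:FF}
If $\cA$ is proper of length $\ell$, then $\kappa(\FF(G,\cA))\geq\ell-1$.
\end{theorem}

Let $\cA$ be proper, with corank $m$ and $k$ elements, and choose $A$ as in Section~\ref{sec:based}. Filling splittings in $X$ have $G_x=A$. Let $Y\subseteq X$ consist of $\partial X$ and all filling splittings with at least two lobes.

\subsection{Splittings with several lobes}

\begin{lemma}\label{lem:lobes}
The subset $Y$ is a subcomplex. It is obtained from $\partial X$ in finitely many steps, each of which attaches pairs $(K,K')$ with
\[ K=X_1*\dots*X_p,\qquad K'\simeq S^{p-2}*Y_1*\dots*Y_p,\qquad p\geq2. \]
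Here $X_j$ and $Y_j$ are the complexes of $(G_j,\cA|_{G_j},A)$, where $G_1,\dots,G_p$ are the lobe groups of a filling splitting.
\end{lemma}

\begin{proof}
Let $G_1,\dots,G_p$ be such lobe groups, and embed $K=X_1*\dots*X_p$ in $X$ by taking wedges along $A$. This complex is contractible, as $G_j\neq A$. A wedge $T_1\vee\dots\vee T_p$ is filling exactly if every $T_j$ is filling. In that case, every $T_j$ is non-trivial and the numbers of lobes add up. Consequently, a filling face of a filling splitting with $p$ lobes has at least $p$ lobes.

So $\partial X$ and the filling splittings with at least $p$ lobes form a subcomplex $Z_p$. We have $Z_2=Y$, and $Z_p=\partial X$ for large $p$. A simplex of $K$ lies outside $Z_{p+1}$ exactly if every $T_j$ is filling with one lobe, and then its lobe groups are $G_1,\dots,G_p$. Thus $Z_p$ is obtained from $Z_{p+1}$ by attaching these $K$ along
\[ K'=\bigcup_j X_1*\dots*Y_j*\dots*X_p. \]
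Now apply Lemma~\ref{lem:join}.
\end{proof}

\begin{corollary}\label{cor:Y}
If $A=1$, then $Y$ is contractible, and so is every $K'$ in Lemma~\ref{lem:lobes}.
\end{corollary}

\begin{proof}
We use induction on the rank of the free group $G$. The groups $G_j$ have smaller rank, so the $Y_j$ and hence the $K'$ are contractible. Therefore $Y\simeq\partial X$, and $\partial X$ is a cone by \eqref{eq:cone}.
\end{proof}

\subsection{Splittings with one lobe}

Let $k'$ be the number of elements of $\cA$ other than $[A]$. So $k'=k-1$ if $A\neq1$, and $k'=0$ if $A=1$.

\begin{lemma}\label{lem:onelobe}
The complex $X$ is obtained from $Y$ by attaching, for $h=m+1,m,\dots,1$ in turn, one pair $(K_\tau,K_\tau')$ for each stem $\tau$ of a filling splitting with one lobe and valence $h$. We have $K_\tau=\Delta_\tau*\mathcal L_\tau$. Put $\ell'=2(m-h+1)+k'-1$.
\begin{enumerate}
\item If $k'=0$ and $h=m+1$, then all vertex groups of $\tau$ other than the base group are trivial, and $K'_\tau=\partial\Delta_\tau*\mathcal L_\tau$ is a wedge of $(m-1)!$ spheres of dimension $2m-3$.
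\item In all other cases, $\kappa(K'_\tau)\geq2m+k'-1$, provided that Theorem~\ref{thm:FF} holds for proper systems of length $\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph of a filling splitting has first Betti number $m$. If it has one lobe, its valence is therefore at most $m+1$. By Lemma~\ref{lem:valence}, the union of $Y$ with the filling splittings of valence at least $h$ is a subcomplex $Z_h$. We have $Z_{m+2}=Y$ and $Z_1=X$. By the same lemma, the simplices of $K_\tau$ outside $Z_{h+1}$ are exactly the filling splittings with stem $\tau$. So $Z_h$ is obtained from $Z_{h+1}$ by attaching the $K_\tau$.

If $\Gamma(\tau)$ is a loop, then $m=1$, $h=2$ and $k'=0$. Here $K'_\tau=\emptyset$, as claimed in (1). Otherwise, $\Gamma(\tau)$ has $h$ edges joining the base vertex to a second vertex, with group $B$ say. Then $\partial\Delta_\tau=S^{h-2}$ and $\mathcal L_\tau=\cS(B,\cA|_B,L)$, where $L$ has $h$ orbits. The system $\cA|_B$ has $k'$ elements and corank $m-h+1$, so its length is $\ell'$. There are three cases.

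If $\ell'=-1$, then $B=1$, which is case (1). Every $\tau*\sigma$ is filling, so $K'_\tau=\partial\Delta_\tau*\cT_{m+1}$. Now use Proposition~\ref{prop:legs}(3).

If $\ell'=0$, then $\cA|_B=\{[B]\}$, and again $K'_\tau=\partial\Delta_\tau*\mathcal L_\tau$. Proposition~\ref{prop:legs}(2) gives $\kappa(K'_\tau)\geq2h-2$.

If $\ell'\geq1$, then $\mathcal L_\tau$ is contractible and
\[ K'_\tau=(\partial\Delta_\tau*\mathcal L_\tau)\cup(\Delta_\tau*\partial\mathcal L_\tau)\simeq S^0*S^{h-2}*\partial\mathcal L_\tau \]
by Lemma~\ref{lem:join}. By Proposition~\ref{prop:legs}(1) and the hypothesis, $\kappa(K'_\tau)\geq1+(h-1)+(\ell'-1)+(h-1)$.

In the last two cases we have obtained $\kappa(K'_\tau)\geq\ell'+2h-2=2m+k'-1$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:FF}]
We use induction on $\ell$. When $A\neq1$, we prove at the same time that $\kappa(Y)\geq\ell-1$.

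\emph{Case 1: $\cA=\emptyset$.} Here $A=1$, $G=F_m$ and $\ell=2m-1$. We restrict the two filtrations above to $\cS_1\subset X$. Each $K$ in Lemma~\ref{lem:lobes} lies in $\cS_1$, because a wedge of $p\geq2$ splittings has non-trivial base group or valence at least two. Each $K_\tau$ with $h\geq2$ also lies in $\cS_1$. The filling splittings with $h=1$ do not. Hence $\cS_1$ is obtained from $\partial\cS_1$ by attaching the following pairs, in this order:
\begin{enumerate}
\item[(a)] the pairs of Lemma~\ref{lem:lobes}, for which $K'$ is contractible by Corollary~\ref{cor:Y};
\item[(b)] the pairs with $h=m+1$, for which $\kappa(K'_\tau)=2m-2$;
\item[(c)] the pairs with $2\leq h\leq m$, for which $\kappa(K'_\tau)\geq2m-1$.
\end{enumerate}
In (c), the induction hypothesis applies because $\ell'=\ell-2(h-1)<\ell$. As $\cS_1$ is contractible, Lemma~\ref{lem:attach} gives $\kappa(\partial\cS_1)\geq2m-2=\ell-1$. By Proposition~\ref{prop:legs}, $\partial\cS_1\simeq\FF(F_m)$.

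\emph{Case 2: $\cA\neq\emptyset$.} Here $A\neq1$ and $\partial X\simeq\FF(G,\cA)$. In Lemma~\ref{lem:onelobe}, we have $\ell'=\ell-2h+1<\ell$ and $2m+k'-1=\ell-1$. Since $X$ is contractible, Lemma~\ref{lem:attach}(2) gives $\kappa(Y)\geq\ell-1$ if $k\geq2$. If $k=1$, it gives $\kappa(Y')\geq\ell-1$, where $Y'$ is obtained from $Y$ by attaching the pairs with $h=m+1$.

Consider one of these pairs $(K_\tau,K'_\tau)$. By \eqref{eq:labels}, we can write $G=A*F$ so that $\tau$ is the wedge of the trivial splitting of $A$ and a filling splitting $\tau_0$ of the free group $F$. Taking the wedge with the trivial splitting of $A$ is an embedding $\iota\colon X(F,1)\to X$. It preserves the quotient graph, and $\iota(T)$ is filling exactly if $T$ is. So it maps the subcomplex $Y_F\subset X(F,1)$ corresponding to $Y$ into $Y$, and it maps $K'_{\tau_0}$ onto $K'_\tau$. We have $K'_{\tau_0}\subseteq Y_F$, because $\tau_0$ belongs to the first step of Lemma~\ref{lem:onelobe}. Thus $K'_\tau$ lies in the subcomplex $\iota(Y_F)$ of $Y$, which is contractible by Corollary~\ref{cor:Y}. Lemma~\ref{lem:attach}(3) now gives $\kappa(Y)\geq\kappa(Y')\geq\ell-1$ for $k=1$ as well.

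It remains to pass from $Y$ to $\partial X$. In Lemma~\ref{lem:lobes}, the coranks of the systems $\cA|_{G_j}$ add up to $m$, and their numbers of elements other than $[A]$ add up to $k-1$. So their lengths $\ell_j\geq1$ add up to $\ell$. By induction,
\[ \kappa(K')\geq(p-1)+\sum_j(\ell_j-1)=\ell-1. \]
Lemma~\ref{lem:attach}(2) gives $\kappa(\partial X)\geq\ell-1$.
\end{proof}

\section{Connectivity of \texorpdfstring{$\PD$}{PD}}\label{sec:PD}

We now prove the corresponding bound for partial decompositions.

\begin{theorem}\label{thm:PD}
If $a$ is proper of length $\ell$, then $\kappa(\PD(G,a))\geq\ell-1$.
\end{theorem}

The main case is $k\leq1$. Until Section~\ref{sec:many}, we assume that $G=A*F_m$ with $m\geq1$, and that $a=\{A\}$ if $A\neq1$ and $a=\emptyset$ if $A=1$. Write $P=\PD(G,a)$ and $X=X(G,A)$.

\subsection{A geometric model}

Let $D$ be the poset of full decompositions in $P$, and let $D^+=D\cup\{\hat1\}$, where $\hat1=\{G\}$. For $N\in d\in D^+$, put $A_N=A\cap N$, which is $A$ or $1$.

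By a \emph{diagram} $E_\bullet$ we mean a family of complexes $E_d$, for $d\in D^+$, such that $E_d\subseteq E_{d'}$ whenever $d\leq d'$. Let $\Theta(E_\bullet)\subseteq E_{\hat1}*D$ consist of the simplices $\sigma*\gamma$ such that $\gamma$ is a chain in $D$ and $\sigma\in E_d$ for all $d\in\gamma$. One of $\sigma$ and $\gamma$ may be empty. This is the double mapping cylinder of
\[ E_{\hat1}\longleftarrow\operatorname*{hocolim}_{d\in D}E_d\longrightarrow D. \]
So a map of diagrams that is a homotopy equivalence for each $d$ induces a homotopy equivalence on $\Theta$. Also, $\Theta(E_\bullet)$ is contractible if every $E_d$ is.

Let $X_d\subseteq X$ be the join of the complexes $X(N,A_N)$ for $N\in d$, embedded by taking wedges along the trivial group. Since $N\neq A_N$ for some $N$, each $X_d$ is contractible. Hence $\Theta(X_\bullet)$ is contractible. Let $U_d\subseteq X_d$ be the subcomplex of splittings with $G_x\neq A$.

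\begin{lemma}\label{lem:model}
We have $P\simeq\Theta(U_\bullet)$. For $A=1$, the equivalence is a zigzag of $\Aut(G)$-equivariant maps.
\end{lemma}

\begin{proof}
Let $P_d$ be the poset of all $y\in P$ that are not full and satisfy $y\leq d$. As $D$ is upward closed, $\Theta(P_\bullet)$ is the order complex of $P$. Let $\cC_d$ be the poset of subgroups $C\neq A,G$ of the form $C=*_{N\in d}\,C_N$, where $C_N$ is a free factor of $N$ containing $A_N$. Note that $C_N=C\cap N$. There are maps of diagrams
\[ P_\bullet\longrightarrow\cC_\bullet\longleftarrow U_\bullet,\qquad y\mapsto\gen{y},\quad T\mapsto G_x. \]
The second reverses the order and is simplicial on the barycentric subdivision.

The map $P_d\to\cC_d$ has the order-preserving section $s(C)=\{C_N:C_N\neq1\}$, and $y\leq s(\gen y)$. So it is a homotopy equivalence. The preimage of $(\cC_d)_{\geq C}$ in $U_d$ is the join of the complexes $X(N,C_N)$. This is contractible, because $C_N\neq N$ for some $N$. So $U_d\to\cC_d$ is a homotopy equivalence as well.
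\end{proof}

\subsection{The filtration by valence}

For a non-trivial stem $\tau\in X$ with $G_x=A$, let $D_\tau=\{d\in D:\tau\in X_d\}$.

\begin{lemma}\label{lem:Dtau}
Suppose that $\tau$ has $p$ lobes and that all its vertex groups other than the base group are trivial.
\begin{enumerate}
\item If $A=1$, then $D_\tau$ is empty for $p=1$ and contractible for $p\geq2$.
\item If $A\neq1$, then $\kappa(D_\tau)\geq p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d\in D_\tau$, so that $\tau=\bigvee_{N\in d}\tau_N$. The base group of $\tau_N$ is $A_N$, and each lobe of $\tau$ belongs to exactly one $\tau_N$. If $A_N=1$, then $\tau_N$ has at least one lobe. Its edges at $x$ form a label $\lambda_j$ for each of its lobes, and $N$ is the free product of these $H_{\lambda_j}$. If $A_N=A\neq1$, then $N$ is generated by the lobe groups of $\tau_N$ together with $A$. Conversely, by \eqref{eq:labels}, every such distribution of lobes and labels defines an element of $D_\tau\cup\{\hat1\}$.

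If $A=1$, labels are unique. So $D_\tau$ is the poset of partitions of the set of lobes into at least two blocks. This is empty for $p=1$ and has a minimum for $p\geq2$.

If $A\neq1$, define $\underline d\leq d$ by replacing each member of $d$ that does not contain $A$ by its factors $H_{\lambda_j}$. Suppose that $d\leq d'$ in $D_\tau$, and that $N\in d$ is contained in $N'\in d'$. Then $\tau_N\subseteq\tau_{N'}$, since these trees are the convex hulls of $Nx$ and $N'x$. So every lobe that is labelled in $d'$ carries the same label in $d$, and $\underline d\leq\underline d'$. Hence $D_\tau$ is homotopy equivalent to the image of $d\mapsto\underline d$. An element of this image is a non-empty set of lobes with a label for each of them, and larger elements are obtained by forgetting lobes. The image is therefore opposite to the face poset of $\Lambda_1*\dots*\Lambda_p$, where $\Lambda_j\neq\emptyset$ is the discrete set of labels of the $j$-th lobe.
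\end{proof}

\begin{proposition}\label{prop:PDfiltration}
The complex $\Theta(X_\bullet)$ is obtained from $\Theta(U_\bullet)$ by attaching, in order of decreasing valence, one pair $(K,K')$ for each non-trivial stem $\tau$ with $G_x=A$.
\begin{enumerate}
\item If $A\neq1$, then $\kappa(K')\geq2m-1$.
\item If $A=1$, then $K'$ is contractible unless $\tau$ is filling with one lobe. In that case, $K'=\partial\Delta_\tau*\mathcal L_\tau$ is a wedge of $(2m-3)$-spheres.
\end{enumerate}
\end{proposition}

\begin{proof}
The simplices outside $\Theta(U_\bullet)$ are the $T*\gamma$ with $T$ non-trivial and $G_x=A$. Let $\tau$ be the stem of $T$. Then $T\in X_d$ if and only if $\tau\in X_d$. Indeed, $X_d$ is a subcomplex, and a refinement of a wedge at vertices other than the base vertex is the wedge of the corresponding refinements. By Lemma~\ref{lem:valence}, we can therefore add these simplices in order of decreasing valence by attaching
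\[ K=\Delta_\tau*\mathcal L_\tau*D_\tau\qquad\text{along}\qquad K'=\partial\Delta_\tau*\mathcal L_\tau*D_\tau. \]

The vertex groups of $\tau$ other than the base group are free, and $\cA$ restricts to the empty system on them. If one of them is non-trivial, then $\mathcal L_\tau$ is contractible by Proposition~\ref{prop:legs}(1), and so is $K'$. Assume that all of them are trivial. Let the $j$-th of the $p$ lobes have $h_j$ half-edges at the base vertex, so that $\sum_j(h_j-1)=m$. A loop has $h_j=2$ and contributes one vertex to $\Delta_\tau$. Any other lobe contributes $h_j$ vertices to $\Delta_\tau$ and a join factor $\cT_{h_j}$ to $\mathcal L_\tau$. It follows that $\partial\Delta_\tau*\mathcal L_\tau$ is a wedge of spheres with
\[ \kappa(\partial\Delta_\tau*\mathcal L_\tau)=\sum_j(2h_j-3)-1=2m-p-1. \]
Both claims now follow from Lemma~\ref{lem:Dtau}.
\end{proof}

\subsection{Several factors}\label{sec:many}

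The remaining case is an instance of the homotopy complementation argument of Bj\"orner--Walker \cite{BW}.

\begin{proof}[Proof of Theorem~\ref{thm:PD}]
For $k=0$ we have $\ell-1=2m-2$, and for $k=1$ we have $\ell-1=2m-1$. In these cases, the theorem follows from Lemma~\ref{lem:model}, Proposition~\ref{prop:PDfiltration} and Lemma~\ref{lem:attach}(2).

For $k\geq2$, we use induction on $\ell$. There is nothing to prove if $\ell=1$, so let $\ell\geq2$ and $P=\PD(G,a)$. Let $\mathcal N\subset P$ be the set of full decompositions $\{N_1,N_2\}$ with $A_1\subseteq N_1$ and $A_2\subseteq N_2$. These are maximal elements of $P$. For $y\geq a$, let $\mu(y)$ be obtained from $y$ by merging the members that contain $A_1$ and $A_2$, if they are distinct. Then $\mu$ is a poset map from $P\setminus\mathcal N$ to itself, and $y\leq\mu(y)\geq\mu(a)\in P\setminus\mathcal N$. So $P\setminus\mathcal N$ is contractible, and $P$ is homotopy equivalent to the wedge of the suspensions of $P_{<y}$ for $y\in\mathcal N$. By Lemma~\ref{lem:intervals}, the interval $[a,y]$ is a product of two intervals whose lengths add up to $\ell-1$. Induction and \eqref{eq:product} give $\kappa(P_{<y})\geq\ell-2$. Hence $\kappa(P)\geq\ell-1$.
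\end{proof}

\section{Non-vanishing and proofs of the main results}\label{sec:end}

\begin{proposition}\label{prop:nonzero}
If $a$ is proper of length $\ell$, then $\PD(G,a)$ and $\FF(G,\cA)$ have non-zero reduced homology with $\Z/2$-coefficients in degree $\ell-2$.
\end{proposition}

\begin{proof}
We may assume that $\ell\geq2$. Both posets have dimension at most $\ell-2$. So it suffices to find a subposet of $\PD(G,a)$ that carries a non-zero $(\ell-2)$-cycle and maps injectively to $\FF(G,\cA)$.

Suppose that $k\geq1$. Choose a basis $t_1,\dots,t_m$ of $F_m$ and an element $1\neq g\in A_1$. Let $V$ be the set of the $\ell$ subgroups $A_2,\dots,A_k$, $\gen{t_j}$ and $\gen{gt_j}$, and call the last two \emph{partners}. For $I\subseteq V$, let $y_I$ have the following members:
\begin{itemize}
\item the group generated by $A_1$, the $A_i\in I$, and the pairs of partners contained in $I$;
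\item the $A_i$ with $i\geq2$ that are not in $I$;
\item the groups $\gen{t_j}$ and $\gen{gt_j}$ in $I$ whose partner is not in $I$.
\end{itemize}
The map $I\mapsto y_I$ preserves the order, sends $\emptyset$ to $a$ and $V$ to $\{G\}$, and is injective even after passing to conjugacy classes. The non-empty proper subsets of $V$ thus give an embedded $(\ell-2)$-sphere.

Now suppose that $G=F_n$ and $a=\emptyset$. Choose a basis $x_1,\dots,x_n$, put $x_0=1$, and regard $0,\dots,n$ as the vertices of a convex polygon. For a set $S$ of at least two vertices, let $F_S=\gen{x_i^{-1}x_j:i,j\in S}$. A \emph{noncrossing hyperforest} is a collection $y$ of such sets with two properties: the bipartite incidence graph between vertices and members of $y$ is a forest, and the convex hulls of two distinct members meet at most in a common vertex. We order these by refinement. The edges of any spanning tree on $\{0,\dots,n\}$ give a basis of $F_n$, so $\{F_S:S\in y\}$ is a partial decomposition. The image of $F_S$ in $\Z^n$ determines $S$. So this map is injective, even after passing to conjugacy classes.

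We claim that if $y<z$ are noncrossing hyperforests whose lengths differ by two, then exactly two others lie between them. The interval $[y,z]$ is a product over the members of $z$, and the claim is clear if two factors are non-trivial. Otherwise, we may assume that $z=\{S\}$ and work in the polygon on $S$. Then $y$ has length two, and there are two cases.
\begin{itemize}
\item We have $y=\{S\setminus\{w\}\}$. An intermediate element is obtained by adding an edge from $w$ to one of its two neighbours.
\item We have $y=\{S_1,S_2,S_3\}$, connected and covering $S$. An intermediate element is obtained by merging two members that meet. If all three contain a vertex $v$, they occupy consecutive angular sectors at $v$, and exactly the two adjacent pairs can be merged. Otherwise, exactly two pairs meet. If $S_1$ and $S_2$ share a vertex outside $S_3$, then they lie in the same closed arc cut out by $S_3$, so $S_1\cup S_2$ does not cross $S_3$. Hence both pairs can be merged.
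\end{itemize}
By the claim, the sum of all chains with $2n-2$ elements strictly between $\emptyset$ and $\{\{0,\dots,n\}\}$ is a cycle modulo two. It is non-zero, because it contains the chain
\[ \{01\}<\{01,12\}<\{012\}<\{012,23\}<\cdots.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
Let $y<z$ lie in the closed interval $[a,\{G\}]$ or $[\cA,\{[G]\}]$. By Lemma~\ref{lem:intervals}, formula \eqref{eq:product} and Theorems~\ref{thm:FF} and~\ref{thm:PD}, the open interval $(y,z)$ satisfies
\[ \kappa\big((y,z)\big)\geq\ell(y)-\ell(z)-1. \]
In particular, it is non-empty if $\ell(y)-\ell(z)\geq2$. So it is pure of dimension $\ell(y)-\ell(z)-2$, and it is spherical. The link of a chain is a join of such intervals. Hence both posets are Cohen--Macaulay of dimension $\ell-2=2m+k-3$. They are not contractible by Proposition~\ref{prop:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
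By Theorem~\ref{thm:products} and Proposition~\ref{prop:legs}(1), it only remains to show that the top homology is not finitely generated. The cycle of Proposition~\ref{prop:nonzero} involves the vertex $\{\gen{x_1}\}$. This vertex has an infinite $\Aut(F_n)$-orbit, even up to conjugacy. So the translates of the cycle span an infinite-dimensional space of top-dimensional cycles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Take $A=1$ and $m=n$. The filling stems with one lobe are the marked theta graphs, based at a vertex. The group $\Aut(F_n)$ permutes them transitively with stabilizer $\Sym_{n+1}$. For each such $\tau$, we have
\[ \widetilde H_{2n-3}(\partial\Delta_\tau*\mathcal L_\tau)=\widetilde H_{2n-3}(\partial\Delta^n*\cT_{n+1})\cong W_{n+1}. \]
These stems are attached in a single step of Proposition~\ref{prop:PDfiltration}, and all other pairs attached there are acyclic. By Lemmas~\ref{lem:attach} and~\ref{lem:model},
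\[ \widetilde H_{2n-3}(\PD(F_n))\cong H_{2n-2}\big(\Theta(X_\bullet),\Theta(U_\bullet)\big)\cong\Ind_{\Sym_{n+1}}^{\Aut(F_n)}W_{n+1}. \]
All maps involved are equivariant, as is the equivalence between $\PD(F_n)$ and $\CB(F_n)$.

For the second statement, consider Case 1 in the proof of Theorem~\ref{thm:FF}. The pairs in (a) are acyclic, those in (b) contribute the same induced module in degree $2n-2$, and those in (c) have no homology below degree $2n-1$. So the induced module surjects onto $H_{2n-2}(\cS_1,\partial\cS_1)\cong\widetilde H_{2n-3}(\FF(F_n))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
Let $\cS=\cS(F_n,\emptyset,\emptyset)$. Filling splittings have finite stabilizers in $\Out(F_n)$, so $C_*(\cS,\partial\cS;\Q)$ is a complex of projective modules. By Theorem~\ref{thm:main}, its only homology is $M_n$, in degree $2n-2$. Its coinvariants form the complex $\mathrm{GC}^{(n)}$, with a graph having $e$ edges placed in degree $e-1$; see \cite[Proposition 27]{CV}. This gives the isomorphism.

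The rational Lie representation of $\Sym_n$ has no coinvariants for $n\geq2$. So Theorem~\ref{thm:homology} gives $H_0(\Out(F_n);M_n)=0$. Finally, Willwacher \cite[Theorem 1.1]{Wil} identifies the weight $n$ part of $\mathfrak{grt}_1$ with the cohomology of $\mathrm{GC}^{(n)}$ in the degree of graphs with $2n$ edges.
\end{proof}

\begin{thebibliography}{BMP26}

\bibitem[AM]{AM} J.~Aygun and J.~Miller, \emph{A degree theorem for the simplicial closure of Auter space}, preprint, 2022.

\bibitem[BW83]{BW} A.~Bj\"orner and J.~W.~Walker, \emph{A homotopy complementation formula for partially ordered sets}, European J. Combin. 4 (1983).

\bibitem[Br\"u26]{Bru26} B.~Br\"uck, \emph{Bond thickenings of the simplicial boundary of Outer space}, arXiv:2608.04456.

\bibitem[BG20]{BG} B.~Br\"uck and R.~Gupta, \emph{Homotopy type of the complex of free factors of a free group}, Proc. Lond. Math. Soc. 121 (2020), 1737--1765.

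\bibitem[BMP25]{BMP25} B.~Br\"uck, J.~Miller and K.~I.~Piterman, \emph{An analogue of Rognes' connectivity conjecture for free groups}, arXiv:2512.19128.

\bibitem[BMP26]{BMP26} B.~Br\"uck, J.~Miller and K.~I.~Piterman, \emph{Counterexamples to Rognes' connectivity conjecture}, arXiv:2612.16744.

\bibitem[BP24]{BP} B.~Br\"uck and K.~I.~Piterman, \emph{Connectivity of partial basis complexes of freely decomposable groups}, arXiv:2410.17121.

\bibitem[BPW24]{BPW} B.~Br\"uck, K.~I.~Piterman and V.~Welker, \emph{The common basis complex and the partial decomposition poset}, arXiv:2402.10484.

\bibitem[CGV05]{CGV} J.~Conant, F.~Gerlits and K.~Vogtmann, \emph{Cut vertices in commutative graphs}, Q. J. Math. 56 (2005).

\bibitem[CV03]{CV} J.~Conant and K.~Vogtmann, \emph{On a theorem of Kontsevich}, Algebr. Geom. Topol. 3 (2003).

\bibitem[GL07]{GL07} V.~Guirardel and G.~Levitt, \emph{Deformation spaces of trees}, Groups Geom. Dyn. 1 (2007).

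\bibitem[GL17]{GL17} V.~Guirardel and G.~Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

\bibitem[HM14]{HM} M.~Handel and L.~Mosher, \emph{Relative free splitting and free factor complexes I: Hyperbolicity}, arXiv:1407.3508.

\bibitem[Har86]{Har} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem[Hat95]{Hat} A.~Hatcher, \emph{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. 70 (1995).

\bibitem[HV98]{HV} A.~Hatcher and K.~Vogtmann, \emph{Cerf theory for graphs}, J. London Math. Soc. 58 (1998).

\bibitem[LV14]{LV} P.~Lambrechts and I.~Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).

\bibitem[MPW]{MPW} J.~Miller, P.~Patzt and J.~C.~H.~Wilson, \emph{On rank filtrations of algebraic $K$-theory and Steinberg modules}, preprint, 2023.

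\bibitem[PeW24]{PeW} D.~Petersen and R.~D.~Wade, \emph{The handlebody group is a virtual duality group}, preprint, 2024.

\bibitem[PiW24]{PiW} K.~I.~Piterman and V.~Welker, \emph{Posets arising from decompositions of objects in a monoidal category}, arXiv:2401.09280.

\bibitem[Qui78]{Qui78} D.~Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).

\bibitem[RW96]{RW} A.~Robinson and S.~Whitehouse, \emph{The tree representation of $\Sigma_{n+1}$}, J. Pure Appl. Algebra 111 (1996).

\bibitem[Rog92]{Rog92} J.~Rognes, \emph{A spectrum level rank filtration in algebraic $K$-theory}, Topology 31 (1992).

\bibitem[\v SW11]{SW} P.~\v Severa and T.~Willwacher, \emph{Equivalence of formalities of the little discs operad}, Duke Math. J. 160 (2011).

\bibitem[Vog24]{Vog} K.~Vogtmann, \emph{The boundary of bordified Outer space}, arXiv:2404.11371.

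\bibitem[Wal88]{Wal} J.~W.~Walker, \emph{Canonical homeomorphisms of posets}, European J. Combin. 9 (1988).

\bibitem[Wil15]{Wil} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015).

\end{thebibliography}

\end{document}
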